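\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Cohomology determines generalized Kummer manifolds]{Generalized Kummer manifolds are determined by their cohomology ring}
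\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, in every dimension $2n\geq 4$, that a hyper-K\"ahler manifold with the integral cohomology ring of a generalized Kummer variety is a deformation of one. It is enough that the Beauville--Bogomolov--Fujiki lattices and the Fujiki constants agree, and that $b_3\neq 0$. The proof determines the general singular fibers of a Lagrangian fibration on a suitable deformation, together with its lattice of sections over a general line. These sections sweep out an exceptional divisor, whose contraction we show to be a finite quotient of an Abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

This paper uses the monodromy of a Lagrangian fibration to recognize the deformation type of its total space. We first fix terminology.

\begin{definition}
Let $X$ be a compact K\"ahler manifold of dimension $2n\geq4$.
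\begin{enumerate}
\item We call $X$ {\bf hyper-K\"ahler} if it is simply connected and $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Its Beauville--Bogomolov--Fujiki form $q$ and {\bf Fujiki constant} $c_X$ satisfy $\int_X x^{2n}=c_X\,(2n-1)!!\,q(x)^n$ for $x\in H^2(X)$.
\item We say that $X$ is of {\bf $\Kum_n$ type} if it is a deformation of the generalized Kummer variety $K_n(S)\subseteq S^{[n+1]}$ of an Abelian surface $S$ \cite{Bea}.
\item A hyper-K\"ahler manifold $X$ is {\bf numerically of $\Kum_n$ type} if
\[
(H^2(X,\Z),q)\simeq U^{3}\oplus\langle-2n-2\rangle,\qquad c_X=n+1,\qquad b_3(X)\neq0,
\]
where $U$ is the hyperbolic plane.
\end{enumerate}
\end{definition}

Manifolds of $\Kum_n$ type satisfy (3), with $b_3=8$.

A main reason to study Lagrangian fibrations is the hope of classifying hyper-K\"ahler manifolds through them. Every deformation class with $b_2\geq5$ is now known to contain one \cite{EM,OA1}, and its base is $\bbP^n$ \cite{OA2}. Varvak \cite{Var} studies which Abelian varieties appear as fibers, and shows that for $b_2\geq7$ the very general fiber of a general fibration is Hodge-generic. So the Mumford--Tate group of that fiber cannot tell deformation types apart, and finer information about the monodromy is needed.

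A basic test for this program is whether cohomology determines the known deformation types. O'Grady \cite{OG08} conjectured this for $K3^{[2]}$, and Debarre--Huybrechts--Macr\`i--Voisin \cite{DHMV} proved it. Fu--Wang--Zheng have since shown that $b_2=23$ characterizes $K3^{[n]}$ type for $n=2$, $n=3$ and $n\geq10$ \cite{FWZ4,FWZ6,FWZ}. We have found no result of this kind in the literature for the other infinite series. Our main theorem treats that series in all dimensions.

\begin{theorem}[=Theorem \ref{main}]
A hyper-K\"ahler manifold which is numerically of $\Kum_n$ type is of $\Kum_n$ type.
\end{theorem}

The form $q$ is primitive of signature $(3,b_2-3)$, so the Fujiki relation recovers $q$ and $c_X$ from the cup product. This gives the following topological form of the result.

\begin{corollary}
Let $X$ be a hyper-K\"ahler manifold whose integral cohomology ring modulo torsion is isomorphic to that of $K_n(S)$. Then $X$ is of $\Kum_n$ type. In particular, this holds if $X$ is homotopy equivalent to $K_n(S)$.
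\end{corollary}

We do not know whether the condition $b_3\neq0$ can be dropped. It is used only in Proposition \ref{period} and in the last assertion of Proposition \ref{discriminant}.

We do not reconstruct an Abelian surface from the fibers. Instead we find the Hilbert--Chow divisor, and recognize it by the following criterion. Define $\delta_X$ by the Fujiki relation
\begin{equation}\label{delta}
\int_X c_2(X)\,x^{2n-2}=\delta_X\,c_X\,(2n-3)!!\,q(x)^{n-1}.
\end{equation}

\begin{theorem}[=Theorem \ref{uniformization}]
Let $X$ be a projective hyper-K\"ahler manifold with $b_2\geq6$. Suppose that $X$ contains a prime exceptional divisor $E$, ruled by curves $C$, with $E\cdot C=-2$ and $q(E)=-\frac43\delta_X$. Then $X$ is birational to a generalized Kummer variety.
\end{theorem}

\subsection*{Proof outline}

Put $d=n+1$. As in \cite{DHMV}, we deform $X$ until its N\'eron--Severi lattice is a hyperbolic plane. Since $b_3\neq0$, this can be done so that both isotropic classes define Lagrangian fibrations $f$ and $f'$ on birational models of $X$. On a general fiber of $f$, the map $f'$ is given by a complete linear system. Because the fibers of $f'$ are Lagrangian, this forces the kernel of the polarization to have trivial monodromy. The resulting Heisenberg symmetry shows that the general singular fibers have type $\mathrm I_1$, and that the discriminant has degree $\delta_X=6d$.

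Next we restrict $f$ to a general line. Here we use the framework of Fu--Wang--Zheng \cite{FWZ}. The splitting of parabolic cohomology into a constant part and an irreducible part with finite monodromy is theirs. So are the roots coming from tangent lines to the discriminant, and the two-forms attached to sections over lines. They work with $n\geq6$, so we prove the statements we need. In our setting the varying part is the root lattice $A_{2d-1}$.

Each weight of $A_{2d-1}$ gives a family of rational curves on a Shafarevich--Tate twist of $X$. A computation with $\mathfrak{sl}_2$ shows that the fundamental weights of index $n$ and $n+1$ give families with volumes in the ratio $4:6$. The second family accounts for the singular fibers of $f'$, which lie over a hypersurface of degree $6d$. It follows that the first sweeps out an exceptional divisor of square $-8d$. Contracting it kills the orbifold second Chern class, and the uniformization theorem of Lu--Taji \cite{LT} applies.

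In \S2 we collect facts on Lagrangian fibrations, uniruled divisors and $H^3$. In \S3 we construct the two fibrations and find their general singular fibers. The exceptional divisor is produced in \S4, and \S5 proves the two theorems above.

\section{Preliminaries}

In this section $X$ is a projective hyper-K\"ahler manifold of dimension $2n\geq4$. We use $q$ to view curve classes as elements of $H^2(X,\Z)^\vee\subseteq H^2(X,\Q)$.

\subsection{Lagrangian fibrations}

\begin{theorem}\label{syz}
Suppose that $b_2(X)\geq5$, and let $L$ be a primitive nef line bundle with $q(L)=0$. Then there is a Lagrangian fibration $f:X\to B=\bbP^n$ with $f^*\cO(1)=L$. It has no multiple fibers in codimension one.
\end{theorem}

Semiampleness is \cite{EM,OA1}, the base is identified in \cite{OA2}, and multiple fibers are excluded in \cite{KimM,KOS}. The primitivity of $f^*\cO(1)$ then follows from \cite{KV}.

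Write $B^\circ$ for the set of regular values, $D$ for the discriminant divisor, and $V=R^1f_*\Z|_{B^\circ}$. The map $f$ is flat and $R^if_*\cO_X\simeq\Omega^i_B$ \cite{Mat05}. The monodromy invariants in $H^2(X_b,\Q)$ are one-dimensional \cite{Mat16}. A local one-form $u$ on $B$ defines a vertical vector field, and its time-one flow satisfies $\exp(u)^*\sigma=\sigma+f^*du$.

If $\rho(X)=2$, then every vertical divisor is proportional to $L$, so the preimage of a prime divisor of $B$ is prime. This restricts the singular fibers as follows.

\begin{theorem}[{\cite[Corollary 1.2]{KOS}, \cite{KimK}}]\label{types}
Suppose that $\rho(X)=2$. Let $z$ be a general point of a component of $D$, and let $g$ be the local monodromy of $V$. One of the following holds.
\begin{enumerate}
\item \textup{(Type $\mathrm I_r$.)} The fiber $X_z$ is a cycle of $r\geq1$ $\bbP^1$-bundles over an Abelian variety, glued along their zero and infinity sections. Each bundle compactifies a semi-Abelian variety. The operator $g$ is unipotent and $\rk(g-1)=1$.
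\item \textup{(Types II, III, IV.)} The fiber is $(C\times A)/G$. Here $C$ is the Kodaira curve of that type, $A$ is Abelian, and the finite group $G$ acts on $A$ freely by translations. The operator $g$ has finite order, $\rk(g-1)=2$, and its two nontrivial eigenvalues are not real.
\end{enumerate}
\end{theorem}

In type $\mathrm I_1$, the smooth locus of $X_z$ is a single orbit of $\exp$, so the N\'eron model has connected special fiber. Thus $g-1$ has torsion-free cokernel on $V$ and on $V^\vee$. Topologically, $X_z$ is the product of a nodal cubic and a real torus. Hence, with any coefficients, the specialization $H^*(X_z)\to H^*(X_b)$ is injective, and in degree one its image is the space of $g$-invariants.

\subsection{Uniruled divisors}

Let $E\subseteq X$ be a uniruled prime divisor. The rational curves covering $E$ are tangent to the kernel of $\sigma|_E$, so exactly one passes through a general point. We call them the {\bf leaves} of $E$. Choose a resolution $e:P\to E$ with a morphism $\pi:P\to Q$ to a smooth projective variety, whose general fibers are the normalized leaves. Then $e^*\sigma=\pi^*\sigma_Q$, with $\sigma_Q$ generically non-degenerate.

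For $x\in H^{1,1}(X)$, compute $\int_E x(\sigma\ol\sigma)^{n-1}$ on $P$ and by the Fujiki relation. For a general leaf $C$ this gives
\begin{equation}\label{volume}
[E]=c\,\Big(\int_Q(\sigma_Q\ol\sigma_Q)^{n-1}\Big)\,[C],
\end{equation}
where $c>0$ depends only on $n$, $c_X$ and $q(\sigma,\ol\sigma)$.

\begin{lemma}\label{avoid}
A birational map $X\dashrightarrow X'$ of hyper-K\"ahler manifolds is an isomorphism near the general leaf of $E$.
\end{lemma}

\begin{proof}
The map and its inverse preserve the symplectic forms, so each is \'etale wherever it is defined. Hence the locus $J\subseteq X$ where the map is not an isomorphism is covered by the positive-dimensional fibers of the graph over $X'$. These are rationally chain connected. So every component of $J$ is uniruled, and it has codimension at least two.

If the general leaf met $J$, then $e^{-1}(J)$ would contain a divisor dominating $Q$. The image of this divisor would be a component of $J$ on which $\sigma^{n-1}$ is a nonzero top-degree form. This is impossible on a uniruled variety.
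\end{proof}

A prime divisor $E$ is {\bf exceptional} if $q(E)<0$. Distinct prime divisors pair non-negatively under $q$.

\begin{theorem}[{\cite{Dru}, \cite{MarP}, \cite[\S6]{MarS}}]\label{exceptional}
Let $E$ be a prime exceptional divisor.
\begin{enumerate}
\item The divisor $E$ is uniruled. On some birational hyper-K\"ahler model it is the exceptional locus of an extremal contraction. Either $E\cdot C=-2$ and the contraction has generically transversal $A_1$ singularities, or $E\cdot C=-1$.
\item The reflection in $E$ is a monodromy operator. A product of such reflections moves any integral class in the positive cone to one which pairs non-negatively with every prime divisor.
\item If a parallel transport of $[E]$ has type $(1,1)$ on a deformation of $X$, then it or its negative is effective.
\end{enumerate}
\end{theorem}

\subsection{The third cohomology group}

For $x\in H^2(X)$, the forms $\beta_x$ below were studied by O'Grady \cite{OG21} and Voisin \cite{Voi}.

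\begin{lemma}\label{beta}
Suppose that $b_3(X)\neq0$. For $x\in H^{1,1}(X,\R)$, define a skew form on $H^3(X)$ by $\beta_x(a,b)=\int_X x\,a\,b\,(\sigma\ol\sigma)^{n-2}$. If $x\neq0$, then $\beta_x\neq0$. If $q(x)<0$, then the Hermitian form $i\beta_x(a,\ol a)$ on $H^{2,1}(X)$ is non-degenerate, with equally many positive and negative eigenvalues.
\end{lemma}

\begin{proof}
Since $H^{0,3}(X)=0$, we have $\sigma^na=0$ for all $a\in H^3(X)$. The same holds on all deformations of $X$. So the polynomial $\int x^{2n-3}ab$ on $H^2(X,\C)$ vanishes to order $n-2$ along $q=0$. It therefore equals $q(x)^{n-2}\beta'_x(a,b)$, with $\beta'_x$ linear in $x$. Polarizing shows that $\beta_x$ is a fixed nonzero multiple of $\beta'_x$ when $x$ has type $(1,1)$.

The Zariski closure of the monodromy group contains $\mathrm{SO}(q)$ \cite{MarS}. By hard Lefschetz, $\beta'_x$ is non-degenerate for K\"ahler $x$. Hence $x\mapsto\beta'_x$ is injective, and the invariant polynomial $\det\beta'_x$ is a nonzero multiple of a power of $q$.

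It remains to compute the signature. We only use the case $b_2\geq5$, and assume this for the last assertion. The set $\{q<0\}$ in $H^{1,1}(X,\R)$ is then connected. The signature is constant on it and changes sign under $x\mapsto-x$, so it is zero.
\end{proof}

\begin{lemma}\label{irregular}
Suppose that $b_2(X)\geq5$ and $b_3(X)\neq0$. Let $E$, $P$ and $Q$ be as above.
\begin{enumerate}
\item If $\pi:P\to Q$ is a $\bbP^1$-bundle, then $b_1(Q)\neq0$.
\item If $E$ is exceptional, then $b_1(Q)\geq\frac12b_3(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\beta_E(a,b)=\int_Pe^*(ab)\,\pi^*(\sigma_Q\ol\sigma_Q)^{n-2}$. In (1), if $b_1(Q)=0$, then $H^3(P)=\pi^*H^3(Q)$. The integrand is then pulled back from $Q$, so $\beta_E=0$. This contradicts Lemma \ref{beta}.

For (2), it suffices to show that $i\beta_E(a,\ol a)\leq0$ on the kernel of $\pi_*e^*:H^{2,1}(X)\to H^{1,0}(Q)$. Generically finite base change preserves this kernel. So we may assume that $P$ is obtained from $Q\times\bbP^1$ by blowing up smooth centers $Z_j$.

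For $a$ in the kernel, $e^*a$ is the sum of a class from $Q$ and of the exceptional classes attached to some $\gamma_j\in H^{1,0}(Z_j)$. By the projection formula, $i\beta_E(a,\ol a)$ is a positive multiple of
\[
-\sum_{\operatorname{codim}Z_j=2}\ i\int_{Z_j}\gamma_j\ol\gamma_j(\sigma_Q\ol\sigma_Q)^{n-2}\leq0.\qedhere
\]
\end{proof}

\subsection{The model fibration}

The following example is not used in the proofs, but it explains the numbers that will appear.

\begin{example}[The Debarre system \cite{Deb}]
Let $(S,H)$ be a general Abelian surface with a polarization of type $(1,d)$. Then $|H|=\bbP^n$. The kernels of the maps $\mathrm{Jac}(C)\to S$, for $C\in|H|$, are the fibers of a Lagrangian fibration on a manifold of $\Kum_n$ type. They carry a polarization of type $(1,\dots,1,d)$ whose kernel does not vary with $C$. A general pencil in $|H|$ has $6d$ nodal members and $2d$ base points. The differences of the base points span a lattice $A_{2d-1}$. \qed
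\end{example}

\section{General singular fibers on a numerical Kummer manifold}

Throughout \S3 and \S4 we fix a deformation class which is numerically of $\Kum_n$ type, and put $d=n+1\geq3$.

\subsection{Two Lagrangian fibrations}

Let $T=\NS(X)^\perp\subseteq H^2(X,\Z)$. When $\NS(X)\simeq U$, the lattice $T$ has rank five and $T^\vee/T\simeq\Z/2d$. For a very general period, $T_\Q$ is a simple Hodge structure with only scalar endomorphisms, and $q(\sigma,\cdot):T\to\C$ is injective with dense image. We call $X$ {\bf very general} if these conditions hold.

\begin{proposition}\label{period}
The deformation class contains a very general $X$ with $\NS(X)\simeq U$ and with no prime exceptional divisor.
\end{proposition}

\begin{proof}
Fix a component of the moduli space of marked manifolds, with lattice $U_1\oplus U_2\oplus U_3\oplus\langle-2d\rangle$. Its period map is surjective \cite{Huy}. Let $\pm\tau_i$ be the vectors of square $-2$ in $U_i$.

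Suppose that the class of a prime exceptional divisor $E$ lies in the even unimodular summand $U_1\oplus U_2\oplus U_3$. By \eqref{volume}, $E$ and its leaf $C$ are then positive integer multiples of one primitive vector. Since $E\cdot C\in\{-1,-2\}$, we get $[E]=[C]$ and $q(E)=-2$.

For each $i$, take a very general manifold with N\'eron--Severi lattice $U_i$. If the proposition fails, each contains a prime exceptional divisor, necessarily of class $\pm\tau_i$. Now take $X$ with
\[
\NS(X)=U_1\oplus\Z\tau_2\oplus\Z\tau_3,
\]
and let $h\in U_1$ be the class of square $2$ in the positive cone. By Theorem \ref{exceptional}(2), we may change the marking so that $h$ pairs non-negatively with all prime divisors. By Theorem \ref{exceptional}(3), we may choose signs so that each $\tau_i$ is effective. Its prime components lie in $h^\perp\cap\NS(X)=\bigoplus\Z\tau_j$, so they have classes $\tau_j$. Thus each $\tau_i$ is the class of a prime divisor $E_i$, with leaves $C_i$ satisfying $E_i\cdot C_j=-2\delta_{ij}$.

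Consider the composite
\[
\pi_{j*}e_j^*\,e_{i*}\pi_i^*:H^1(Q_i)\to H^3(X)\to H^1(Q_j).
\]
It can be computed over a dense Zariski open subset of $Q_j$, since restriction is injective on $H^1$. For $i\neq j$ the general leaf of $E_j$ misses $E_i$, so the composite is zero. For $i=j$, the divisor $E_i$ is smooth along its general leaf, and the self-intersection formula gives multiplication by $-2$. Hence $b_3(X)\geq\sum_i b_1(Q_i)\geq\frac32b_3(X)$ by Lemma \ref{irregular}(2). This is a contradiction.
\end{proof}

On such an $X$ the closed movable cone is the closed positive cone \cite[\S6]{MarS}. Its walls are orthogonal to classes of bounded negative square \cite{AV}, and $U$ contains finitely many of these. So each of the two isotropic generators $L,L'$ of this cone is nef on some birational model. We choose $X$ so that $L$ is nef, and let $X'$ be a model on which $L'$ is nef. Theorem \ref{syz} gives
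\[
f:X\to B=\bbP^n,\qquad f':X'\to\bbP^n.
\]
We keep this notation until the end of \S4. Everything proved about $f$ also holds for $f'$.

The bundle $L'$ is $f$-ample, and $h^0(X,L')=d$. Since $q(L,L')=1$, the Fujiki relation gives $L^n\cdot L'^n=n!\,d$. So $h^0(X_b,L')=d$ as well.

\subsection{The very general fiber}

The next lemma is a weak form of \cite[Theorem 5.3]{Var}. We give a direct proof, along the lines of \cite[Lemma 5.1]{Var} and \cite[Proposition 2.4]{FWZ}.

\begin{lemma}\label{simple}
The very general fiber $X_b$ is a simple Abelian variety.
\end{lemma}

\begin{proof}
Since $T$ has rank five and only scalar Hodge endomorphisms, $f$ is not isotrivial \cite[Lemma 6.3]{KLM}. So its period map is generically finite \cite{Bak}.

The monodromy group is generated by the operators $g$ of Theorem \ref{types}, and it permutes the isotypic factors of $X_b$. As $\rk(g-1)\leq2$, an operator $g$ which moves a factor must swap two elliptic factors, with $g^2=1$ on their sum. It would then have eigenvalue $-1$, which is excluded. So every factor is invariant. The invariants in $H^2(X_b,\Q)$ are one-dimensional, so there is only one factor. Thus $X_b$ is isogenous to $A^k$ with $A$ simple.

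Suppose that $k\geq2$. A local monodromy operator $g$ has either a single nontrivial Jordan block or a simple eigenvalue, so it does not commute with $M_k(\Q)$. Hence some $gxg^{-1}-x$ with $x\in M_k(\Q)$ is a nonzero rational endomorphism of $X_b$. Its rank on $H^1$ is at most four, so $\dim A\leq2$. Then $A$ has fewer than $2\dim A\leq n$ moduli, a contradiction.
\end{proof}

\begin{lemma}\label{complete}
The rational map $(f,f'):X\dashrightarrow\bbP^n\times\bbP^n$ is generically finite. For general $b$, the restriction $H^0(X,L')\to H^0(X_b,L')$ is an isomorphism.
\end{lemma}

\begin{proof}
Suppose that the map is not dominant. Let $(\xi,\xi')$ be a nonzero covector conormal to its image at a very general point $(b,b')$. Then $\xi\neq0$, and $f^*\xi=-f'^*\xi'$ along the fiber $\Phi\subseteq X_b$ over this point. The vector field dual to this form is tangent to the fibers of both Lagrangian fibrations, hence to $\Phi$. It is a nonzero constant field on the simple Abelian variety $X_b$, so $\Phi$ is dense in $X_b$. Then $f'$ factors through $f$, which is absurd.

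It follows that no nonzero section of $L'$ vanishes on a general $X_b$. The two spaces of sections both have dimension $d$.
\end{proof}

\subsection{The kernel of the polarization}

Let $\varphi:V^\vee\to V$ be the polarization given by $L'$, and let $K=\operatorname{coker}\varphi$. This is the local system of translations of $X_b$ which preserve $L'|_{X_b}$. It has order $d^2$. Its constancy in the known deformation types underlies Kim's construction of dual fibrations \cite{KimD}.

\begin{proposition}\label{kernel}
The local system $K$ is constant.
\end{proposition}

\begin{proof}
Work over a small ball $\Delta\subseteq B^\circ$ on which Lemma \ref{complete} applies. Each $\kappa\in K$ acts on $f^{-1}(\Delta)$ by translation by a torsion section. Such a translation is the exponential of a closed form, so it preserves $\sigma$. On $X_b$ we have $f'\circ\kappa=g_\kappa(b)\circ f'$, where $\kappa\mapsto g_\kappa(b)\in\mathrm{PGL}_d$ is the Heisenberg representation. This representation is unique up to conjugacy. So we can write $g_\kappa(b)=a(b)g_\kappa a(b)^{-1}$, with $a$ holomorphic and $g_\kappa$ constant.

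Put $y=a(b)^{-1}f'$. Near a general point, $(b,y)$ are coordinates on $X$, and $\kappa$ acts by $y\mapsto g_\kappa y$. The fibers of $f'$ are the integral manifolds of $dy=v\cdot y$, where $v=-a^{-1}da$ is a $\mathfrak{pgl}_d$-valued one-form on $\Delta$. Their translates by $\kappa$ are also Lagrangian, and correspond to $\mathrm{Ad}(g_\kappa)v$. Two Lagrangian complements to $T_xX_b$ differ by a symmetric map
\[
T_bB\to T_xX_b\simeq T_b^*B.
\]
Thus $v-\mathrm{Ad}(g_\kappa)v$ defines a symmetric map for every $\kappa$.

Choose matrices $\hat g_\lambda$ of finite order lifting the $g_\lambda$. Those with $\lambda\neq0$ form a basis of $\mathfrak{pgl}_d$, on which $K$ acts by distinct nontrivial characters. Write $v=\sum_{\lambda\neq0}\eta_\lambda\otimes\hat g_\lambda$, and let $w_\lambda$ be the rational vector field on $X_b$ obtained by pulling back $\hat g_\lambda$ along $y$. By independence of characters, each tensor $\eta_\lambda\otimes w_\lambda$ is symmetric.

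Suppose that $\eta_\lambda\neq0$ at a very general point $b$. Then $w_\lambda$ is everywhere proportional to the constant vector field $\partial$ on $X_b$ defined by $\eta_\lambda$. Since $d\geq3$, we can choose independent eigenvectors $\theta_0,\theta_1,\theta_2\in H^0(X_b,L')$ of $\hat g_\lambda$ whose eigenvalues $\zeta_0,\zeta_1,\zeta_2$ are not all equal. The derivative of $\log(\theta_i/\theta_0)$ along $w_\lambda$ is $\zeta_i-\zeta_0$. Therefore
\[
(\zeta_2-\zeta_0)\,\partial\log(\theta_1/\theta_0)=(\zeta_1-\zeta_0)\,\partial\log(\theta_2/\theta_0).
\]
As $X_b$ is simple, $\partial$ is tangent to no prime divisor. Comparing poles gives
\[
(\zeta_2-\zeta_0)\operatorname{div}(\theta_1/\theta_0)=(\zeta_1-\zeta_0)\operatorname{div}(\theta_2/\theta_0).
\]
The two divisors are nonzero and distinct. So the $\zeta_i$ are distinct and lie on a real line in $\C$. This is impossible for three points of the unit circle.

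Hence $v=0$, and the injective homomorphism $\kappa\mapsto g_\kappa(b)$ does not depend on $b$. It trivializes $K$.
\end{proof}

Each $\kappa\in K$ now defines a birational automorphism of $X$ over $B$. It fixes $L$, hence all of $\NS(X)$, and so it is regular. The pairs consisting of some $\kappa$ and a lift to $L'$ form a Heisenberg group $\wt K$. Every representation of $\wt K$ of central weight one is a sum of copies of the $d$-dimensional irreducible representation $H^0(X,L')$.

\begin{corollary}\label{c2}
We have $c_2(X)\cdot L^{n-1}\cdot L'^{n-1}=6d^2(n-1)!$. Equivalently, $\delta_X=6d$.
\end{corollary}

\begin{proof}
The higher direct images of $L'$ vanish, and $f_*L'$ is locally free of rank $d$. The action of $\wt K$ shows that it is the tensor product of $H^0(X,L')$ with a line bundle. That line bundle has a one-dimensional space of sections, so it is trivial. Thus $\chi(L'\otimes L^k)=d\binom{k+n}{n}$. Comparing the coefficient of $k^{n-1}$ with Riemann--Roch gives
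\[
\frac{c_2(X)\cdot L^{n-1}\cdot L'^{n-1}}{12\,((n-1)!)^2}=\frac{d^2}{2\,(n-1)!}.
\]
The value of $\delta_X$ follows by polarizing \eqref{delta}.
\end{proof}

\subsection{The discriminant}

The degree computation below follows Sawon \cite{Saw}.

\begin{proposition}\label{discriminant}
All general singular fibers of $f$ have type $\mathrm I_1$, and $L'$ has degree one on their leaves. The divisor $D$ has degree $6d$, and none of its components is a hyperplane.
\end{proposition}

\begin{proof}
Let $z$ be a general point of a component $D_1$ of $D$, and let $Z_z$ be the reduced singular locus of $X_z$. It is a disjoint union of Abelian varieties of dimension $n-1$. It is stable under $K$, so $d$ divides $h^0(Z_z,L')>0$. We compare this with the equality $L'^n\cdot X_z=n!\,d$.

In types II, III and IV, computing on $C\times A$ gives $d=\deg(L'|_C)\,h^0(Z_z,L')$. Hence $\deg(L'|_C)=1$, and $C$ is a cuspidal cubic. A line bundle of degree one on such a curve has a base point. So the base locus of $|L'|$ meets the general leaf of $f^{-1}(D_1)$. Since $L'$ is globally generated on $X'$, this contradicts Lemma \ref{avoid}.

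In type $\mathrm I_r$, let $a_1,\dots,a_r$ be the degrees of $L'$ on the rulings. The two sections of each $\bbP^1$-bundle are numerically equivalent. So $L'$ has the same degree on all $r$ components of $Z_z$, and
\[
d=\frac{a_1+\dots+a_r}{r}\,h^0(Z_z,L').
\]
Thus all $a_i=1$ and $h^0(Z_z,L')=d$.

The restriction $H^0(X,L')\to H^0(Z_z,L')$ is equivariant, and nonzero by Lemma \ref{avoid}. It is therefore an isomorphism. The components of $Z_z$ split $H^0(X,L')$ into $r$ subspaces, permuted transitively by $\wt K$. By Frobenius reciprocity, each is an irreducible representation of its stabilizer which occurs with multiplicity one. So there are only finitely many such splittings.

Consequently $f'$ maps $Z=\bigcup_zZ_z$ into finitely many linear spaces of dimension $d/r-1$. But $Z$ is a multisection of the family of leaves, so $\sigma|_Z$ has generic rank $2n-2$. The fibers of $f'$ are isotropic, so $\dim f'(Z)\geq n-1$. Hence $d/r\geq n$, which forces $r=1$.

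Now let $Y$ be the preimage of a general line. On $Y$ we have an exact sequence
\[
0\to f^*\Omega_B\to T_X\to f^*T_B\to\mathcal C\to0,
\]
where $\mathcal C$ is a line bundle on the union of the $\deg D$ critical loci $Z_z$. Classes of positive even codimension from $B$ vanish on $Y$, so $c_2(X)|_Y=\sum_z[Z_z]$. Therefore
\[
c_2(X)\cdot L^{n-1}\cdot L'^{n-1}=\deg D\cdot(n-1)!\,d,
\]
and Corollary \ref{c2} gives $\deg D=6d$.

Finally, the leaves of $f^{-1}(D_1)$ have degree one for the $f$-ample bundle $L'$, so they cannot break. We may therefore take $P\to Q$ to be a $\bbP^1$-bundle \cite[II.2]{Kol}. By Lemma \ref{irregular}(1), $Q$ has a nonzero holomorphic one-form $\eta$. The map $p:Q\to D_1$ has Abelian general fibers, which are Lagrangian for $\sigma_Q$. For a K\"ahler form $\omega$ on $Q$, consider the closed $(1,0)$-currents
\[
p_*(\sigma_Q\wedge\ol\eta\wedge\omega^{n-2})\qquad\text{and}\qquad p_*(\eta\wedge\omega^{n-1}).
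\]
Contraction with $\sigma_Q$ identifies $T_zD_1$ with the one-forms on the general fiber. So the first current is nonzero if $\eta$ is nonzero on that fiber, and the second is nonzero otherwise. On $\bbP^{n-1}$ every closed $(1,0)$-current vanishes. Hence $D_1$ is not a hyperplane.
\end{proof}

The local system $V_\Q$ is semisimple, and it is isotypic by Lemma \ref{simple}. It has a monodromy operator with $\rk(g-1)=1$, so it is irreducible.

\section{Sections over a general line}

Let $\bbG$ be the Grassmannian of lines in $B$. Fix a general $\ell\in\bbG$, let $j:\ell^\circ=\ell\cap B^\circ\hookrightarrow\ell$, and put $Y=f^{-1}(\ell)$. Recall that $\pi_1(\ell^\circ)\to\pi_1(B^\circ)$ is surjective.

\subsection{The lattice attached to a line}

The Leray filtration on $H^2(Y,\Q)$ has graded pieces $\Q L$, $H^1(\ell,j_*V_\Q)$ and $\Q L'$. For $x\in H^2(Y,\Q)$, write $x|_{X_b}=\mu(x)L'|_{X_b}$. The filtration is multiplicative, so any product of three classes in $\ker\mu$ vanishes. Hence there is a quadratic form $q_Y$ with
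\begin{equation}\label{qY}
\int_Yx^{n+1}=\tfrac12\,d\,(n+1)!\;\mu(x)^{n-1}q_Y(x).
\end{equation}
By the Fujiki relation, $q_Y$ restricts to $q$ on $H^2(X,\Q)$. So we have an orthogonal decomposition
\[
H^2(Y,\Q)=H^2(X,\Q)\oplus N_\Q,\qquad H^1(\ell,j_*V_\Q)=L^\perp/L=T_\Q\oplus N_\Q.
\]
On $L^\perp/L$ we have $q_Y(x)=\int_Yx^2L'^{n-1}/(d\,(n-1)!)$. Up to sign, this is the cup product followed by the pairing $\varphi^{-1}$ on $V_\Q$.

Put $\Gamma=H^1(\ell,j_*V)$. It has rank $\deg D-4n=2n+6$, so $\dim N_\Q=2d-1$.

\begin{lemma}\label{unimodular}
The group $\Gamma$ is a unimodular lattice containing $T$ primitively. The maps
\[
H^1_c(\ell^\circ,V^\vee)\to H^1(\ell,j_*V^\vee)\xrightarrow{\varphi}\Gamma
\]
are surjective, and the second has finite kernel.
\end{lemma}

\begin{proof}
Remove a subset of codimension two from $B$ so that all remaining fibers are smooth or of type $\mathrm I_1$, and call the result $B^\flat$. This changes neither $H^{\leq2}(B)$ nor $H^{\leq2}(X)$. For a prime $p$, the sheaf $R^1f_*\F_p$ on $B^\flat$ is the direct image of $V/p$. We have $H^1(X,\F_p)=0$, and $H^2(B^\flat,\F_p)$ maps isomorphically onto $\F_pL$. So the Leray spectral sequence shows that $V/p$ has no invariants, and gives injections
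\[
T/p\hookrightarrow H^1(B^\flat,R^1f_*\F_p)\hookrightarrow H^1(B^\circ,V/p)\hookrightarrow H^1(\ell^\circ,V/p).
\]
Thus $H^1(\ell^\circ,V)$ is torsion-free and contains $T$ primitively. Its quotient by $\Gamma$ embeds in the sum of the cokernels of the operators $g-1$. These are torsion-free, so $\Gamma$ is primitive too.

View $V^\vee$ inside $V$ through $\varphi$. Proposition \ref{kernel} gives $(g-1)V\subseteq V^\vee$. Since $(g-1)V^\vee$ is primitive in $V^\vee$, it follows that $(g-1)V=(g-1)V^\vee$. This says that
\[
0\to j_*V^\vee\to j_*V\to K\to0
\]
is exact on $\ell$, with $K$ a constant sheaf. As $H^1(\ell,K)=0$, the second map in the statement is onto, with finite kernel. The first is onto because $j_*V^\vee/j_!V^\vee$ has finite support.

By Poincar\'e duality, an element of $\Gamma_\Q$ which pairs integrally with $\Gamma$ therefore lies in $H^1(\ell^\circ,V)$. By primitivity it lies in $\Gamma$. The same duality shows that the form is integral on $\Gamma$.
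\end{proof}

Let $N=\Gamma\cap N_\Q$, and let $W$ be its monodromy group as $\ell$ varies. By Lemma \ref{unimodular}, $\Gamma$ projects onto $T^\vee$ and onto $N^\vee$, and it induces an isomorphism
\[
N^\vee/N\simeq T^\vee/T\simeq\Z/2d.
\]
Monodromy fixes $T$, so $W$ acts trivially on $N^\vee/N$. The next lemma and its proof are those of \cite[Proposition 2.6 and Lemma 2.7]{FWZ}.

\begin{lemma}\label{radon}
The form $h=-q_Y$ is positive definite on $N$, and $N_\Q$ is an irreducible representation of the finite group $W$. Let $\Pi\subseteq B$ be a general plane, and $\Pi^\vee\subseteq\bbG$ its plane of lines. If we give $N_\Q$ weight zero, then $\IH^2(\Pi^\vee,N_\Q)\simeq T_\Q$ as Hodge structures.
\end{lemma}

\begin{proof}
We have $\Omega_B|_\ell\simeq\cO(-2)\oplus\cO(-1)^{n-1}$ and $R^if_*\cO_X=\Omega_B^i$, so $h^2(\cO_Y)=1$. Thus $N$ has type $(1,1)$. By \eqref{qY} it is primitive with respect to an ample class from $X$, so $h$ is positive definite.

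Let $\mathcal R$ be the Radon transform on $\Pi^\vee$ of the simple perverse sheaf $\mathrm{IC}_\Pi(V_\Q)$. By the decomposition theorem and \cite[Theorems 5.3 and 5.5]{Bry}, it is the sum of one simple nonconstant perverse sheaf and of shifted constant sheaves. Its generic stalk is $H^1(\ell,j_*V_\Q)$, concentrated in one degree. The projective bundle formula gives
\[
\mathbb H^{-2}(\Pi^\vee,\mathcal R)=\IH^1(\Pi,V_\Q),\qquad
\mathbb H^{0}(\Pi^\vee,\mathcal R)=\IH^3(\Pi,V_\Q)\oplus\IH^1(\Pi,V_\Q)(-1).
\]
So the constant part of $\mathcal R$ is $\IH^1(\Pi,V_\Q)$, which equals $\IH^1(B,V_\Q)$ by weak Lefschetz. It contains $T_\Q$, and it has dimension at most $b_2-2$ by the decomposition theorem for $f$. Hence it equals $T_\Q$, and the simple summand is $\mathrm{IC}(N_\Q)$.

By hard Lefschetz, $\mathbb H^0(\Pi^\vee,\mathcal R)\simeq T_\Q(-1)^2$. The constant summand accounts for one copy, which leaves the other for $\mathrm{IC}(N_\Q)$.
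\end{proof}

\begin{proposition}\label{typeA}
We have $(N,h)\simeq A_{2d-1}$, and $W\subseteq\fS_{2d}$.
\end{proposition}

\begin{proof}
By Proposition \ref{discriminant}, the curve $D\cap\Pi$ has a component which is not a line. Let lines $\ell_\epsilon$ approach a general tangent line of this component. Near the point of tangency we have $\epsilon=x^2-u$, where $u$ is a local equation of $D$. By the Thom--Sebastiani formula, the vanishing cycles are one-dimensional with monodromy $-1$. So $W$ contains a reflection.

Let $\alpha\in N$ be a primitive vector which it negates. The reflection is trivial on $N^\vee/N$, and some vector of $N^\vee$ pairs to $1$ with $\alpha$. Hence $h(\alpha)$ divides $2$.

If $N$ had vectors of norm one, they would span $N_\Q$ by irreducibility, and $N$ would be unimodular. So $h(\alpha)=2$. Again by irreducibility, the roots of $N$ span $N_\Q$, and all components of the root system have the same type. The group $\Z/2d$ is a subquotient of the discriminant group of the root lattice. That group has exponent at most $4$ in types $D$ and $E$, and exponent $k+1$ in type $A_k$. Since $2d\geq6$ and $\rk N=2d-1$, the root system is $A_{2d-1}$. Comparing discriminants shows that it generates $N$. Finally, the isometries of $A_{2d-1}$ which act trivially on its discriminant group form $\fS_{2d}$.
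\end{proof}

We identify $N_\Q$ with the hyperplane $\sum s_i=0$ in $\Q^{2d}$. Let $\varepsilon_i\in N^\vee$ be the projection of the $i$-th basis vector, and put $\varepsilon_I=\sum_{i\in I}\varepsilon_i$. The vectors $\varepsilon_I$ with $|I|=a$ are exactly the shortest vectors of one coset of $N$. They have norm $a(2d-a)/2d$.

\subsection{Sections and their two-forms}

\begin{lemma}\label{first}
The general leaves in the singular fibers of $f'$, viewed in $X$, are sections of $f$ over general lines. They have class $L'$, and they sweep out a divisor of class $6d\,L'$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{discriminant} to $f'$, and use Lemma \ref{avoid}. A general leaf $C$ has $L\cdot C=1$ and, by \eqref{volume}, class $L'$. So $f$ maps it isomorphically onto a line. Each irreducible family of leaves has dimension $2n-2=\dim\bbG$, and it sweeps out a divisor dominating $B$.

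Suppose that such a family does not dominate $\bbG$. Then some line through a very general point $b$ carries a positive-dimensional family of sections. The Abelian scheme over this line then has a nonzero constant part. By Lemma \ref{simple}, this constant part is isogenous to $X_b$. Translating one section by it gives a rational curve through every point of $X_b$. This makes $X$ uniruled, which is absurd.
\end{proof}

Fix one such section $C_0$ over $\ell$. We get more sections by passing to Shafarevich--Tate twists \cite{MarL,VerT,AR}. Let $\eta_{ik}=d\log(x_i/x_k)$ be the standard cocycle generating $H^1(B,\Omega_B)$. For $t\in\C$, let $X^t\to B$ be obtained by regluing $X$ along the maps $\exp(t\eta_{ik})$. These manifolds form a smooth family with symplectic forms $\sigma_t$. A partition of unity identifies them smoothly with $X$ over $B$, by fiberwise translations. Under this identification $[\sigma_t]=[\sigma]+c_0tL$, for a constant $c_0\neq0$. In particular $q(\sigma_t,\ol\sigma_t)$ is constant. For small $t$, the manifold $X^t$ is hyper-K\"ahler.

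The local sections of $Y\to\ell$ form a torsor under $\Omega_B|_\ell/j_*V^\vee$. Moreover $H^0(\ell,\Omega_B|_\ell)=0$, and $H^1(\ell,\Omega_B|_\ell)$ is spanned by $\eta$. So for a cocycle representing $\xi\in H^1(\ell,j_*V^\vee)$, there is a unique way to write
\begin{equation}\label{cocycle}
t\eta_{ik}=\xi_{ik}+u_i-u_k,
\end{equation}
with $t\in\C$ and $u_i$ local sections of $\Omega_B|_\ell$. The curves $\exp(u_i)C_0$ glue to a section $C_\xi\subseteq X^t$. Every section of any $X^t$ over $\ell$ arises in this way from exactly one $\xi$.

Using $q_Y$, write the class of a section $C$ in $H^2(Y,\Q)$ as
\[
[C]=R+s,\qquad R=L'+aL+\tau,\qquad a\in\Z,\quad\tau\in T^\vee,\quad s\in N_\Q.
\]
Here $R$ is the class of $C$ in $X^t$. The equation $\int_C\sigma_t=0$ gives $t=-q(\sigma,\tau)/c_0$. If $t$ is small, then $X^t$ is projective, because $L$ and $R$ span an indefinite rational plane in $H^{1,1}(X^t)$ \cite{Huy}. Let $s_0$ be the vector $s$ attached to $C_0$.

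\begin{lemma}\label{height}
The map $C\mapsto(\tau,s)$ has image $(0,s_0)+\Gamma$, and all its fibers have the same finite size $\nu$. We have
\begin{equation}\label{eqheight}
q(R)=h(s)-h(s_0).
\end{equation}
Moreover $s_0\in N^\vee$ and $2s_0\in N$.
\end{lemma}

\begin{proof}
Lift $\xi$ to $H^1_c(\ell^\circ,V^\vee)$. It is then represented by a compactly supported smooth section of the Abelian scheme over $\ell^\circ$. Translation by this section is a diffeomorphism of $Y$ which carries $[C_0]$ to $[C_\xi]$. It preserves $\mu$, and hence $q_Y$ by \eqref{qY}. So $q_Y(C_\xi)=q_Y(C_0)$, which is \eqref{eqheight}.

For $x\in L^\perp$, the number $x\cdot(C_\xi-C_0)$ is the cup product of $x$ and $\xi$. So the image of $[C_\xi]-[C_0]$ in $L^\perp/L$ is $\varphi(\xi)$, up to a universal sign. The first assertion now follows from Lemma \ref{unimodular}.

Since $q(R)=2a+q(\tau)$, equation \eqref{eqheight} gives
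\[
h(x)+2h(s_0,x)\equiv q(\tau)\pmod2\qquad\text{for all }(\tau,x)\in\Gamma.
\]
Taking $\tau=0$ and $x$ in the even lattice $N$ shows that $s_0\in N^\vee$. Comparing $(\tau,x)$ with $(-\tau,-x)$ shows that $2s_0$ pairs integrally with $N^\vee$.
\end{proof}

Now let $\ell$ move in a small ball $O\subseteq\bbG$. The solution of \eqref{cocycle} varies holomorphically, and $t$ stays constant because $\tau$ does. So each section $C$ extends to a map $O\times\bbP^1\to X^t$. The pullback of $\sigma_t$, like any holomorphic two-form on $O\times\bbP^1$, comes from a two-form $\omega(C)$ on $O$.

Call a two-form on $O$ {\bf regular} if it is a branch of a holomorphic two-form on a smooth projective variety generically finite over $\bbG$. Regular forms make up a vector space. By taking traces, a regular form which is single-valued on some finite cover extends holomorphically to every smooth projective model of that cover. In particular, a monodromy-invariant regular form is zero.

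\begin{lemma}\label{forms}
There is a $W$-equivariant linear map $s\mapsto\omega_s$, from $N_\Q$ to regular two-forms, such that $\omega(C)=\omega_s$ for every section $C$ with invariants $(\tau,s)$.
\end{lemma}

\begin{proof}
We have $\omega(C_\xi)=\omega(C_0)+du_i$, where $u_i$ is viewed as a one-form on an open subset of $O\times\bbP^1$. This is an affine function of $\xi$. So it factors through an affine function $\omega(\tau,s)$ on $T_\Q\oplus N_\Q$.

Suppose that $t$ is small. Then $C$ lies in a component of the Hilbert scheme of the projective manifold $X^t$ which is generically finite over $\bbG$. Hence $\omega(C)$ is regular. Continuation along a loop $\gamma$ of general lines replaces $C$ by a section with invariants $(\tau,\gamma s)$.

The points of $(0,s_0)+\Gamma$ with small $t$ span $T_\Q\oplus N_\Q$ affinely, because $q(\sigma,\cdot)$ embeds $T$ densely in $\C$. So every $\omega(\tau,s)$ is regular, and continuation sends it to $\omega(\tau,\gamma s)$. In particular $\omega(\tau,0)$ is invariant, hence zero. Thus $\omega(\tau,s)$ is linear in $s$ and independent of $\tau$.
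\end{proof}

Put $\omega_i=\omega_{\varepsilon_i}$. Then $\sum_i\omega_i=0$ and $\omega_s=\sum_is_i\omega_i$.

\begin{lemma}\label{rankone}
For every $i$ we have $\omega_i\wedge\omega_i=0$.
\end{lemma}

\begin{proof}
We may assume that $n\geq3$. Write $T_\ell\bbG=\mathcal S^\vee\otimes\mathcal Q$, with $\mathcal S$ of rank two. Each $\omega(C)$ vanishes on the family of lines through a point $b$, since evaluation at $b$ maps this family into the Lagrangian fiber over $b$. So $\omega_i$ lies in the summand $\bigwedge^2\mathcal S\otimes\mathrm{Sym}^2\mathcal Q^\vee$, and is given by a quadratic form on $\mathcal Q$. If $\omega_i^2\neq0$, this quadratic form has rank at least two. Then $\omega_i^2$ stays nonzero on the Grassmannian $\bbG_3$ of lines in a general $\bbP^3\subseteq B$.

Let $\Sigma\to\bbG$ be a smooth projective model of the cover of degree $2d$ defined by the $W$-set $\{\varepsilon_1,\dots,\varepsilon_{2d}\}$. The $\omega_i$ are the branches of one holomorphic two-form $\omega$ on $\Sigma$. Take a general flag $\Pi\subseteq\bbP^3$. By Kleiman transversality, the preimages $\Sigma_2\subseteq\Sigma_3$ of $\Pi^\vee\subseteq\bbG_3$ are smooth, of dimensions two and four.

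The normal bundle of $\Pi^\vee$ in $\bbG_3$ has determinant $\cO(1)$. So the section $\omega^2$ of $K_{\Sigma_3}$ restricts to a nonzero section of $K_{\Sigma_2}\otimes\cO(-1)$. This gives $h^{2,0}(\Sigma_2)\geq3$. On the other hand, the permutation representation is $\Q\oplus N_\Q$. So $H^{2,0}(\Sigma_2)$ is the $(2,0)$-part of $H^2(\Pi^\vee)\oplus\IH^2(\Pi^\vee,N_\Q)$. By Lemma \ref{radon} this is one-dimensional, a contradiction.
\end{proof}

\subsection{The exceptional divisor}

For a finite $W$-invariant set $\Phi\subseteq N_\Q$, define
\[
v(\Phi)=\int_\bbG\sum_{s\in\Phi}(\omega_s\wedge\ol\omega_s)^{n-1}.
\]
Let $\Phi_a=\{\varepsilon_I:|I|=a\}$, let $\Phi_{\mathrm{rt}}$ be the set of roots, and put $v_0=v(\Phi_{n-1})$.

\begin{lemma}\label{sl2}
We have $v_0>0$, $v(\Phi_n)=4v_0$ and $v(\Phi_{n+1})=6v_0$. If $d=3$, then $v(\Phi_{\mathrm{rt}})=12v_0$. If $d=4$, then $v(\Phi_{\mathrm{rt}})=2v_0$.
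\end{lemma}

\begin{proof}
Fix a point of $O$, and trivialize the top exterior power there. Let $\mathfrak{sl}_2$ act on $(\C^2)^{\otimes2d}$, viewed as the space of functions on subsets of $\{1,\dots,2d\}$. The raising and lowering operators are
\[
(e\psi)(I)=\sum_{i\in I}\psi(I\smallsetminus i),\qquad(e^*\psi)(I)=\sum_{i\notin I}\psi(I\cup i).
\]
They are adjoint for the standard Hermitian product. Let $\psi_a$ be the function $I\mapsto\omega_{\varepsilon_I}^{n-1}$, supported on the subsets of size $a$. By Lemma \ref{rankone},
\[
\psi_{n-1}(J)=(n-1)!\prod_{i\in J}\omega_i,\qquad\psi_{n-1+k}=\frac{e^k}{k!}\psi_{n-1}.
\]
The relation $\sum_i\omega_i=0$ gives $e^*\psi_{n-1}=0$. So $\psi_{n-1}$ is a lowest weight vector, of weight $2(n-1)-2d=-4$. Therefore
\[
\|\psi_{n-1+k}\|^2=\binom4k\|\psi_{n-1}\|^2,
\]
and we integrate this over $\bbG$.

Since $C_0$ is a leaf of a divisor, $\omega_{s_0}^{n-1}\neq0$. This form is a linear combination of the $\psi_{n-1}(J)$, so $v_0>0$. For $d=3$, use $\sum_{i\neq k}|\omega_i-\omega_k|^2=12\sum_i|\omega_i|^2$. For $d=4$, use $(\omega_i-\omega_k)^2=-(\omega_i+\omega_k)^2$.
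\end{proof}

\begin{proposition}\label{divisor}
Some projective deformation $X^t$ of $X$ contains a prime exceptional divisor $E$ with $q(E)=-8d$, whose leaves satisfy $E\cdot C=-2$.
\end{proposition}

\begin{proof}
Let $R$ be the class of a section $C\subseteq X^t$ with $t$ small, and let $s$ be its vector. Let $\Phi(R)$ be the set of vectors in $s+N$ of norm $h(s)$. By Lemma \ref{height}, the sections over $\ell$ of class $R$ have their vectors in $\Phi(R)$, and each vector occurs $\nu$ times. A family of such sections sweeps out a divisor exactly when its two-form is generically non-degenerate. In that case it is birational to the space of leaves of the divisor. Let $E_R$ be the union of all these divisors. Summing \eqref{volume} gives
\begin{equation}\label{ER}
[E_R]=c\,\nu\,v(\Phi(R))\,R,
\end{equation}
with $c$ independent of $t$. For $R=L'$ and $t=0$, Lemma \ref{first} yields
\begin{equation}\label{lower}
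c\,\nu\,v(\Phi(L'))\geq6d.
\end{equation}

Next we bound $h(s_0)$. By Lemma \ref{height}, the coordinates of $s_0$ lie all in $\frac12+\Z$ or all in $\Z$. In the first case $h(s_0)\in\frac d2+2\Z_{\geq0}$. In the second case, $\omega_{s_0}^{n-1}\neq0$ and Lemma \ref{rankone} show that at least $n-1$ coordinates are nonzero. So $h(s_0)\geq\max(2,d-2)\geq\frac d2$. In both cases $k=2h(s_0)-d$ is a non-negative integer.

Now choose a section whose vector lies in $\Phi_n$. This is possible because $s_0\in N^\vee$ and $\Gamma$ projects onto $N^\vee$. We may change its invariant $\tau$ by any element of $T$, so we may take $t$ small. Its class $R$ satisfies $\Phi(R)=\Phi_n$ and
\[
q(R)=\frac{d^2-1}{2d}-h(s_0)=-\frac{1+dk}{2d}.
\]
By \eqref{ER} and Lemma \ref{sl2}, the divisor $E=E_R$ is nonzero. All its components are positive multiples of the negative class $R$, so $E$ is prime and exceptional. Write $[E]=mR$, where $m=q(E,L)$ is an integer. Theorem \ref{exceptional}(1) gives
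\begin{equation}\label{adj}
-E\cdot C=\frac{m(1+dk)}{2d}\in\{1,2\}.
\end{equation}
Hence $1+dk$ divides $4d$, and therefore divides $4$. So $k=0$, or else $d=3$ and $k=1$.

Together with the bounds on $h(s_0)$, this leaves three cases. In each of them, \eqref{ER}, \eqref{lower} and Lemma \ref{sl2} give $m\geq24\,d\,v_0/v(\Phi(L'))$.
\begin{enumerate}
\item $d=3$, $k=1$ and $\Phi(L')=\Phi_{\mathrm{rt}}$. Then $m\geq6$, so $-E\cdot C\geq4$.
\item $d=4$, $k=0$ and $\Phi(L')=\Phi_{\mathrm{rt}}$. Then $m\geq48$, so $-E\cdot C\geq6$.
\item $k=0$ and $\Phi(L')=\Phi_{n+1}$. Then $m\geq4d$, so $-E\cdot C\geq2$.
\end{enumerate}
By \eqref{adj}, only the last case occurs, and equality holds in it. Thus $E\cdot C=-2$ and $q(E)=(4d)^2q(R)=-8d$.
\end{proof}

\section{The deformation type}

\subsection{Recognizing the Hilbert--Chow divisor}

We will use three results on finite quotients.
\begin{enumerate}
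\item[(a)] Let $\ol X$ be a projective klt variety with numerically trivial canonical class. If its orbifold second Chern class has degree zero against an ample divisor, then $\ol X$ is the quotient of an Abelian variety by a finite group acting freely in codimension one \cite{LT}.
\item[(b)] If a symplectic quotient singularity has a symplectic resolution, then its group is generated by symplectic reflections, that is, by elements with fixed space of codimension two \cite{VerO}.
\item[(c)] If $V_0$ is the reflection representation of a Weyl group $G$ of type $D_k$ with $k\geq4$, or of type $E$, then $(V_0\oplus V_0)/G$ has no symplectic resolution \cite{GK}.
\end{enumerate}

\begin{theorem}\label{uniformization}
Let $X$ be a projective hyper-K\"ahler manifold with $b_2\geq6$. Suppose that $X$ contains a prime exceptional divisor $E$, ruled by curves $C$, with $E\cdot C=-2$ and $q(E)=-\frac43\delta_X$. Then $X$ is birational to a generalized Kummer variety.
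\end{theorem}

\begin{proof}
After passing to a birational model, let $X\to\ol X$ be the contraction of Theorem \ref{exceptional}(1). The variety $\ol X$ is simply connected, with canonical singularities and trivial canonical class, and $b_2(\ol X)=b_2(X)-1$. Let $H$ be very ample on $\ol X$. A general complete intersection surface in $\ol X$ has only $A_1$ singularities, and their number is $-\frac12E^2\cdot H^{2n-2}$. Resolving one of them adds $2-\frac12=\frac32$ to the second Chern number. Since $q(E,H)=0$, the Fujiki relations give
\begin{align*}
c_2^{\mathrm{orb}}(\ol X)\cdot H^{2n-2}&=\big(c_2(X)+\tfrac34E^2\big)\cdot H^{2n-2}\\
&=\big(\delta_X+\tfrac34q(E)\big)\,c_X\,(2n-3)!!\,q(H)^{n-1}=0.
\end{align*}
By (a), $\ol X=A/G$ for an Abelian variety $A$. We may assume that $G$ contains no translations, so that it acts faithfully on $\operatorname{Lie}A$.

The representation $\operatorname{Lie}A$ has a unique invariant two-form up to scale, and this form is symplectic. So it is either irreducible or of the form $V_0\oplus V_0^\vee$ with $V_0$ irreducible. Its commutant has dimension $\dim H^{1,1}(A)^G=b_2(\ol X)-2\geq3$. Hence $\operatorname{Lie}A=V_0\oplus V_0$ with $V_0$ self-dual, and uniqueness of the two-form makes $V_0$ orthogonal. The character of $V_0$ is rational, since $H_1(A,\C)\simeq V_0^4$.

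As $\ol X$ is simply connected, $G$ is generated by elements with fixed points. By (b), it is generated by symplectic reflections with fixed points. The singular locus of $\ol X$ has just one component of codimension two, and it has transversal type $A_1$. So these generators form a single conjugacy class of involutions. They act on $V_0$ as reflections. Thus $G$ is an irreducible simply laced Weyl group of rank $n$.

Let $r_1,\dots,r_n$ be simple reflections. Each has a fixed point, so the image of $x\mapsto r_i(x)-x$ is an Abelian surface $A_i\subseteq A$. The product map $A\to\prod_iA_i$ has invertible differential, so it is surjective. Hence $G$ has a fixed point, which we take as the origin. By (c), $G=\fS_{n+1}$.

Let $\Lambda$ be the root lattice of type $A_n$, and write $H_1(A,\Q)=H_\Q\otimes\Lambda$. For a root $\alpha$, put $H_\Z=\{x\in H_\Q:x\otimes\alpha\in H_1(A,\Z)\}$. This lattice does not depend on $\alpha$. It defines an Abelian surface $S$ and an equivariant isogeny
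\[
S\otimes\Lambda=\Big\{x\in S^{n+1}:\sum x_i=0\Big\}\longrightarrow A,
\]
which is injective on each $S\otimes\alpha$. So the image of $x$ is fixed by a transposition exactly when the two corresponding coordinates of $x$ agree. In particular, the kernel consists of points $(a,\dots,a)$ with $(n+1)a=0$.

Suppose that the kernel contains such a point with $a\neq0$. Choose $x\in S\otimes\Lambda$ whose coordinates are distinct and form a union of cosets of $\langle a\rangle$. The image of $x$ in $A$ has a nontrivial stabilizer which contains no transposition. This contradicts (b).

So $A=S\otimes\Lambda$, and $\ol X$ is the fiber over $0$ of the sum map $S^{(n+1)}\to S$. This fiber is birational to $K_n(S)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{main}
A hyper-K\"ahler manifold which is numerically of $\Kum_n$ type is of $\Kum_n$ type.
\end{theorem}

\begin{proof}
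By Corollary \ref{c2}, the deformation class has $\delta_X=6d$. By Proposition \ref{divisor}, it has a projective member containing a prime exceptional divisor with $E\cdot C=-2$ and $q(E)=-8d=-\frac43\delta_X$. Since $b_2=7$, Theorem \ref{uniformization} shows that this member is birational to some $K_n(S)$. Birational hyper-K\"ahler manifolds are deformation equivalent \cite{Huy}.
\end{proof}

\end{document}
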